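\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}\newcommand{\A}{\mathbb A}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cF}{\mathcal F}\newcommand{\cW}{\mathcal W}
\newcommand{\bC}{\mathbf C}\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
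\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}\newcommand{\bU}{\mathbf U}\newcommand{\bV}{\mathbf V}
\newcommand{\mm}{\mathfrak m}\newcommand{\eps}{\varepsilon}\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}\newcommand{\de}{\delta}\newcommand{\Ga}{\Gamma}

\begin{document}
\title[Multiple mixing and spherical configurations]{Multiple mixing and spherical configurations\\ in dense subsets of the integer lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge5$ and let $\Delta\subseteq\Z^d$ be a finite set lying on a sphere. We show that every set $S\subseteq\Z^d$ of positive upper Banach density contains an isometric copy of $qn\Delta$, for some $q=q(S,\Delta)$ and all large integers $n$. The configuration may have any number of points and may span the whole space. Neither the sphere nor the bound $d\geq5$ can be dispensed with. The proof combines a multiple mixing theorem for $\Z^d$-actions, relative to the distal factor, with a counting lemma for nilsequences obtained from unipotent dynamics.
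\end{abstract}
\maketitle

\section{Introduction}

\subsection{Existing Results I: Spherical Configurations in Subsets of $\R^d$}
For a measurable subset $S$ of $\R^d$ or $\Z^d$, write
\[\de^*(S)=\lim_{N\to\infty}\sup_t N^{-d}\,|S\cap(t+[0,N)^d)|\]
for its upper Banach density. Furstenberg, Katznelson and Weiss \cite{FKW} showed that a planar set with $\de^*(S)>0$ realizes all large distances. Bourgain \cite{B} extended this to all large dilates of a non-degenerate simplex of $d$ points in $\R^d$. By an example of Graham \cite{Gr}, such a statement can only hold for \emph{spherical} configurations, those that lie on a sphere.

Lyall and Magyar \cite{LM} used weak hypergraph regularity to treat products of simplices, and asked whether every spherical configuration has this property in high enough dimension. This was recently confirmed.

\begin{thmA}[Magyar and Sun \cite{MS}]
Let $\Delta$ be a finite spherical configuration, and let $d$ be large in terms of its number of points. Then every $S\subseteq\R^d$ with $\de^*(S)>0$ contains an isometric copy of $\la\Delta$ for all large $\la$.
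\end{thmA}

\subsection{Existing Results II: Products of Simplices in Subsets of $\Z^d$}
In the lattice the scale must be restricted by a divisibility condition, since $S$ may be a sublattice. Magyar treated distances in $\Z^5$ \cite{M08} and simplices of $n$ points in $\Z^{2n+3}$ \cite{M09}. The most general published result of this kind appears to be the following.

\begin{thmB}[Lyall and Magyar \cite{LM}]
Let $\Delta=\Delta_1\times\dots\times\Delta_r\subseteq\Z^d$, where $\Delta_i\subseteq\Z^{2n_i+3}$ is a non-degenerate simplex of $n_i$ points. If $S\subseteq\Z^d$ and $\de^*(S)\geq\de>0$, then $S$ contains an isometric copy of $q\la\Delta$ for all large $\la$ with $\la^2\in\N$, where $q=q(\de,\Delta)$. For an $r$-dimensional rectangle one may take $d=5r$.
\end{thmB}

The lattice problem for general spherical configurations is proposed in \cite{MS}. In both theorems the dimension grows with the configuration, and for the Cauchy--Schwarz method in the lattice there is a clear reason. Repeated use of that inequality produces parallelepipeds inscribed in a sphere, and in dimension $d$ these have at most $d$ edge directions.

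\subsection{New Results I: Spherical Configurations in Subsets of $\Z^d$}
Call $\la>0$ \emph{admissible} if $\la^2$ is a perfect square ($d$ odd), a sum of two squares ($d\equiv2\bmod 4$), or any integer ($4\mid d$). Positive integers are always admissible. Our main result solves the lattice problem without raising the dimension.

\begin{thm}\label{main}
Let $d\geq5$ and let $\Delta\subseteq\Z^d$ be a finite spherical configuration. If $S\subseteq\Z^d$ and $\de^*(S)>0$, then there are $q=q(S,\Delta)\in\N$ and $\la_0=\la_0(S,\Delta)$ such that $S$ contains an isometric copy of $q\la\Delta$ for every admissible $\la\geq\la_0$.
\end{thm}

Thus $\Z^5$ suffices for every cyclic lattice polygon, and $\Z^{\max(r,5)}$ suffices for the $r$-dimensional cube. The conclusion fails for every non-spherical $\Delta$, and for $d\leq4$ it already fails for two points; see Section \ref{app}. If $\Delta$ spans $\R^d$, then the admissible $\la$ are the only ones with $\la^2\in\N$ for which $\la\Delta$ embeds in $\Q^d$, by the classical description of rational similitudes.

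\emph{Quantitative Remark.} The proof gives no bounds. In contrast with Theorem B, our $q$ depends on $S$ and not only on its density.

\subsection{New Results II: Multiple Mixing over the Distal Factor}
The next theorem takes the place of the Cauchy--Schwarz inequality. Let $I=\{0,\dots,k\}$. A sequence of probability measures $\sigma_n$ on $(\Z^d)^I$ is \emph{pairwise equidistributed} if, for all $i\neq j$, the limit
\[c_{ij}(\alpha)=\lim_n\E_{h\sim\sigma_n}e(\alpha\cdot(h_j-h_i))\]
exists for every $\alpha\in\mathbb T^d$, and $\sum_\alpha|c_{ij}(\alpha)|^m<\infty$ for some $m\in\N$.

\begin{thm}\label{mix}
Let $(X,\cX,\mu,T)$ be an ergodic $\Z^d$-system with maximal distal factor $\cD$, and let $\sigma_n$ be pairwise equidistributed. Then for all $f_j\in L^\infty(X)$,
\[\lim_n\E_{h\sim\sigma_n}\Bigl\|\E\Bigl(\prod_jT^{h_j}f_j\Bigm|\cD\Bigr)-\prod_jT^{h_j}\E(f_j|\cD)\Bigr\|_2=0.\]
\end{thm}

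The hypothesis concerns only pairs, however large $k$ is. Ledrappier's example \cite{Led} shows that it cannot be weakened to $h_j-h_i\to\infty$, even for mixing systems.

Theorem \ref{mix} owes much to the solution of Rokhlin's problem in \cite{O}. The ordered arrays, their saturation (after Austin \cite{Au}), the rectangle identities, and the resulting groups of unimodular functions with their finite blocks all come from that paper. We need relative versions for $\Z^d$ and prove them in Section \ref{arrays}. The final step of \cite{O} uses entropy and is specific to $\Z$. We replace it by an argument in the spirit of Bieri and Strebel \cite{BS}.

\subsection{Notations and Outline}
We write $e(t)=e^{2\pi it}$, $\|t\|=\operatorname{dist}(t,\Z)$, and $\A$, $\A_f$ for the adeles and finite adeles of $\Q$. Probability spaces are standard and null sets are ignored. The symbol $c(\cdot)$ denotes bounded non-decreasing functions with $c(\eps)\to0$ as $\eps\to0$.

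Section \ref{red} deduces Theorem \ref{main} from Theorem \ref{mix} and a counting lemma. The counting lemma is proved in Section \ref{count}, and Theorem \ref{mix} in Sections \ref{mixing} and \ref{arrays}.

\section{Reduction of Theorem \ref{main} to a counting lemma}\label{red}

A spherical subset of $\Z^d$ lies on a sphere with rational centre. After a translation and an integer dilation we may therefore assume that $\Delta=\{v_0,\dots,v_k\}\subseteq\Z^d$ with $k\geq1$ and $|v_0|=\dots=|v_k|$.

\subsection{Measures on integer similitudes}
A \emph{similitude} with multiplier $m>0$ is a matrix $M$ with $M^TM=m\,\mathrm{Id}$ and $\det M>0$. The \emph{content} of an integer matrix is the greatest common divisor of its entries.

Let $\bS=\mathrm{Spin}_d$, acting on vectors through $\mathrm{SO}_d$. As $d\geq5$, this group is absolutely almost simple and is isotropic over every $\Q_p$. The space $\bS(\A)/\bS(\Q)$ is compact. Fix a compact open subgroup $K=\prod K_p$ of $\bS(\A_f)$ which preserves $\hat\Z^d$ and meets $\bS(\Q)$ trivially.

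\begin{lem}\label{arith}
\emph{(i)} There is $C_0\in\N$ such that for every admissible $\la$ there is an integer similitude with multiplier $(C_0\la)^2$ and content $O(1)$.

\emph{(ii)} For all primes $p$, all $j\geq1$ and all primitive $\beta,z\in\Z_p^d$,
\[\E_{\ka\in K_p}e(\beta\cdot\ka z/p^j)=O(p^{-3j/2}),\qquad \mathbb P_{\ka\in K_p}(p^j\mid\beta\cdot\ka z)=O(p^{-j}).\]
\end{lem}

Let $B_n$ be integer similitudes of bounded content, with multipliers $m_n\to\infty$, converging to a matrix $\hat B$ over $\hat\Z$. Conjugation by $B_n$ lifts to a $\Q$-automorphism $\iota_n$ of $\bS$.

Choose $s\in\bS(\A)/\bS(\Q)$ at random, conditioned on both $s$ and $\iota_n(s)$ lying in $\cW=\bS(\R)K\bS(\Q)/\bS(\Q)$. This event has positive probability for large $n$, as Section \ref{count} will show. Write $\iota_n(s)=\ka\gamma$ and $s=\ka'\gamma'$ with $\ka,\ka'\in\bS(\R)K$ and $\gamma,\gamma'\in\bS(\Q)$. Then
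\begin{equation}\label{M}
M=\gamma B_n\gamma'^{-1}=\ka^{-1}B_n\ka'
\end{equation}
is an integer similitude with multiplier $m_n$. Let $\sigma_n$ be its law.

\subsection{Nilsequences and a Counting Lemma}
Let $\bG$ be a unipotent $\Q$-group. A map into $\bG$ is polynomial if its logarithm is. Polynomial maps of bounded degree generate a unipotent $\Q$-group under pointwise multiplication. A \emph{character} of a unipotent $\Q$-group is a $\Q$-homomorphism to the additive group.

Call a polynomial map $g:\R^d\to\bG(\R)$ \emph{generic} if $g\in\bH(\R)$ for some $\Q$-group $\bH$ of polynomial maps $h$ with $h(0)=1$, such that $\bH$ is stable under the dilations $h\mapsto h(t\,\cdot)$ and
\begin{equation}\label{gen}
t\mapsto\chi(g(t\,\cdot))\text{ has an irrational coefficient for each character }\chi\neq0\text{ of }\bH.
\end{equation}

Any finitely many nilsequences on $\Z^d$ can be written as
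\begin{equation}\label{psi}
\psi_j(x)=F_j(x\bmod Q,\ g(x)\Ga),
\end{equation}
with $g$ generic, $\Ga\subseteq\bG(\Q)$ a lattice and $F_j$ continuous. Indeed, they are continuous functions of some $g_0(x)\Ga_0$ with $g_0$ polynomial and $g_0(0)=1$; see \cite{L}. Take a dilation-stable $\bH$ of least dimension such that $g_0=g\gamma$, with $g\in\bH(\R)$ and $\gamma$ a rational polynomial map. If \eqref{gen} failed, some nonzero homogeneous character would be rational at $g$, and we could replace $\bH$ by its kernel. Finally, $\gamma(x)\Ga_0$ is periodic, which gives \eqref{psi}.

Generic maps have the following property.

\smallskip
\noindent(E) \emph{Let $Z=(Z_1,\dots,Z_r):\Z^a\to(\Z^d)^r$ be a polynomial map whose image is closed under multiplication by squares, including $0$. Let $\bC_Z\leq\bG^r$ be the least $\Q$-group containing all $(h(Z_i(n)))_i$ with $h\in\bH(\R)$. Then $(g(Z_i(n))\Ga)_i$ is well distributed in $\bC_Z(\R)\Ga^r/\Ga^r$ along every coset of every finite index subgroup of $\Z^a$.}
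\smallskip

By \eqref{gen}, a nonzero character of $\bC_Z$ takes both the value $0$ and an irrational value on this sequence. So it gives a polynomial with an irrational non-constant coefficient, and (E) follows from Leibman's criterion \cite{L}.

Let $\bC\leq\bG^I$ be the least $\Q$-group containing $(h(x+Mv_j))_j$ for all $h\in\bH(\R)$, all $x\in\R^d$ and all real similitudes $M$. Define
\begin{align*}
\cN_n(\psi)&=\E_{M\sim\sigma_n}\E_{x\in\Z^d}\prod_j\psi_j(x+Mv_j),\\
\cM(\psi)&=\E_{\hat x\in(\Z/Q)^d}\,\E_{\ka,\ka'\in K}\int_{\bC(\R)\Ga^I/\Ga^I}\prod_jF_j(\hat x+\ka\hat B\ka'v_j,\ y_j)\,dy.
\end{align*}

\begin{prop}[Counting Lemma]\label{CL}
We have $\cN_n(\psi)\to\cM(\psi)$ as $n\to\infty$.
\end{prop}

We need two further facts. Here $\|\cdot\|_{U^s}$ is the Gowers--Host--Kra seminorm.

\begin{lem}[A generalized von Neumann inequality]\label{vN}
There are $s$ and $c(\cdot)$, depending only on $\Delta$ and $\hat B$, such that $|\cM(\psi)|\leq c(\min_j\|\psi_j\|_{U^s})$ whenever all $|F_j|\leq1$.
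\end{lem}

\begin{lem}\label{pair}
The laws of $(Mv_j)_j$, with $M\sim\sigma_n$, are pairwise equidistributed.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
The correspondence principle gives an ergodic system $X$ and a set $A$ of measure $\de=\de^*(S)$, such that $S$ contains a translate of $\{h_j\}$ whenever $\int\prod_jT^{h_j}1_A\,d\mu>0$. Let $\cX_{\rm nil}$ be the join of the Host--Kra factors. It is an inverse limit of nilsystems, and functions orthogonal to it have all seminorms zero \cite{HK,Gri}.

By the uniform Furstenberg--Katznelson theorem \cite{FK}, there is $c_0=c_0(\de,k)>0$ such that $\E_{t\in\Z}\int\prod_jT_j^tf\geq c_0$, for all commuting $T_0,\dots,T_k$ and all $0\leq f\leq1$ with $\int f\geq\de/2$. Choose a continuous $0\le f\le1$ on a nilsystem factor with
\[\|f-\E(1_A|\cX_{\rm nil})\|_1<\min(\de/2,\ c_0/(k+1)).\]
Write its values $\psi$ along an orbit in the form \eqref{psi}, with $0\leq F\leq1$, and put $q=C_0Q$.

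Suppose the theorem fails along admissible $\la_n\to\infty$. Let $B_n$ be $Q$ times the matrix that Lemma \ref{arith}(i) gives for $\la_n$. Pass to a subsequence along which $B_n\to\hat B$ and
\[\E_{M\sim\sigma_n}\int\prod_jT^{Mv_j}f_j\,d\mu\to\int\bigotimes_jf_j\,d\nu\qquad(f_j\in L^\infty(X))\]
for a self-joining $\nu$ of $X$. Then $\nu(A^I)=0$. Let $\nu'$ be the relatively independent extension of the restriction of $\nu$ to $\cX_{\rm nil}^{\otimes I}$. We claim that $\nu=\nu'$.

By Proposition \ref{CL}, Lemma \ref{vN} and approximation, $|\int\bigotimes f_j\,d\nu'|\leq c(\min\|f_j\|_{U^s})$ for all $1$-bounded $f_j$. Apply this to the functions $\bar f_jT^hf_j$ and average over $h$. We find that the ergodic averages of $\bigotimes f_j$ under the diagonal action tend to $0$ in $L^2(\nu')$ if some $f_j\perp\cX_{\rm nil}$.

The factor $\cD$ is reached from $\cX_{\rm nil}$ by a transfinite tower of isometric extensions, and we climb it using Furstenberg's unique ergodicity argument. Suppose that $\nu=\nu'$ on $Y^I$, where $Y\supseteq\cX_{\rm nil}$, and let $Y'$ be an isometric extension of $Y$. Let each $f_j$ be a bounded function on $Y$ times a continuous function on the fibre. The ergodic averages of $\bigotimes f_j-\bigotimes\E(f_j|Y)$ tend to $0$ in $L^2(\nu')$. They are equicontinuous on the fibres over $Y^I$, on which $\nu'$ induces Haar measure. So their suprema over the fibres tend to $0$ in measure, and $\nu=\nu'$ on $Y'^I$.

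Limit steps are immediate, so $\nu=\nu'$ on $\cD^{\otimes I}$. Theorem \ref{mix} and Lemma \ref{pair} now give the claim. It follows that $\cM(\psi,\dots,\psi)<c_0$.

For a skew-symmetric integer matrix $u$ put $M(u)=\det(1-u)\,(1+u)(1-u)^{-1}$. The matrices $tM(u)$, and also the matrices $t^2M(u)$, are Zariski dense in the similitudes. Since $Q\mid\hat B$, property (E) gives
\[\cM(\psi,\dots,\psi)=\E_u\E_{t\in\Z}\E_{\hat x}\E_{x\in\Z^d}\prod_jF(\hat x,\ g(x+tM(u)v_j)\Ga)\geq c_0,\]
a contradiction.
\end{proof}

\subsection{Proof of Lemmas \ref{arith}, \ref{vN} and \ref{pair}}

\begin{proof}[Proof of Lemma \ref{arith}]
(i) First let $\la=n\in\N$. For odd $p$ the lattice $\Z_p^d$ splits off two hyperbolic planes. The rotation with eigenvalues $n,n^{-1}$ on both planes, and $1$ elsewhere, has trivial spinor norm. So there is $a_p\in\bS(\Q_p)$ of operator norm $|n|_p^{-1}$. For $p=2$, one hyperbolic plane over $\Q_2$ gives the same up to a bounded factor. Take $a_p=1$ if $p\nmid n$. Some $\gamma\in\bS(\Q)$ differs from $(a_p)$ by an element of a fixed compact set, and $C_0n\gamma$ is as required.

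In general $\la^2=m'n^2$, where $4\nmid m'$, $\gcd(m',n)\mid 2$, and $m'$ is the norm of a primitive Gaussian integer ($d\equiv2\bmod4$) or of a primitive integer quaternion ($4\mid d$). Compose $C_0n\gamma$ with blockwise multiplication by that element. At each prime one of the two factors has bounded inverse, and outside a fixed finite set of primes that inverse is integral. So the content stays bounded.

(ii) Each $K_p$-orbit of primitive vectors has at least $c_1p^{j(d-1)}$ elements modulo $p^j$, with $c_1>0$ fixed. For almost all $p$ this holds because $K_p$ is transitive on the primitive vectors of a given length, by Witt's theorem. For the other $p$ it follows from Hensel's lemma and compactness.

The exponential sum is constant on the orbit of $\beta$. By Parseval its squared modulus is therefore $O(p^{jd-2j(d-1)})=O(p^{-3j})$. Summing over the multiples of $\beta$ gives the second bound.
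\end{proof}

\begin{proof}[Proof of Lemma \ref{pair}]
Apply Proposition \ref{CL} with $\psi_j=\bar\psi_i=e(\alpha\cdot x)$ and the other functions equal to $1$. If $\alpha$ is irrational, then $\bH$ is a nonzero space of linear forms and $\bC$ projects onto the coordinates $i,j$. So the limit is $0$.

If $\alpha$ has order $b$, the limit is $\E\,e(\alpha\cdot\ka\hat B\ka'(v_j-v_i))$, which factors over the prime powers $p^l\,\|\,b$. By Lemma \ref{arith}(ii), $p^r$ divides $\hat B\ka'(v_j-v_i)$ with probability $O(p^{-r})$. Hence each factor is $O(\sum_{r\leq l}p^{-r-3(l-r)/2})=O(p^{-l})$. So $c_{ij}(\alpha)=O(b^{-1/2})$, and $m=2d+3$ will do.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vN}]
Write $\|f\|_{H_1,\dots,H_r}$ for the box seminorm along subgroups $H_i$ of an acting abelian group. We use two known inequalities for $1$-bounded functions. Both are uniform in the system.
\begin{itemize}
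\item[(a)] For commuting transformations $A_j,A'_j$, the quantity $|\E_{t\in\Z}\int\prod_jA_j^{t^2}A_j'^{\,t}f_j|$ is at most $c(\|f_0\|)$. Here the seminorm is taken along the groups $\langle A_jA_0^{-1}\rangle$, $j\geq1$, each repeated $O_k(1)$ times. This is \cite[Theorem 1.1]{KKL} for one fixed family of polynomials in $\Z^{2k+2}$, transferred to systems.
\item[(b)] Let $(H_1,\dots,H_r)$ be a random tuple of subgroups of bounded torsion-free rank, and $(H_i')$ an independent copy. Then $\E\|f\|_{H_1,\dots,H_r}\leq c(\E\|f\|_{(H_i+H'_j)_{i,j}})$. This is the limiting form of the Bessel inequality \cite[Theorem 1.24]{TZ}.
\end{itemize}

Choose $a,a'\in\hat\Z^d$ as follows. At each $p$, the vector $a$ is primitive and isotropic, $a'\perp a$, and $\frac12|a'|^2$ is a nonzero $p$-adic integer which is a unit for almost all $p$. Moreover the Eichler transformations
\[E(t)v=v+t\bigl((v\cdot a)a'-(v\cdot a')a\bigr)-\tfrac12t^2|a'|^2(v\cdot a)a\qquad(t\in\Z)\]
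come from $K$; this is arranged by scaling $a'$ at finitely many primes.

The functions $\tilde\psi_j(x,\hat x)=F_j(\hat x,g(x)\Ga)$ generate a system for the group $\Z^d\times(\Z/Q)^d$. By (E) and the invariance of Haar measure,
\[\cM(\psi)=\E_u\E_{\ka,\ka',\ka''}\E_t\E_{x,\hat x}\prod_j\tilde\psi_j\bigl(x+t^2M(u)v_j,\ \hat x+\ka\hat B\ka''E(t)\ka'v_j\bigr).\]
Put $w_j=v_j-v_0$, $z=\ka\hat B\ka''a$ and $r_j=-\frac12|a'|^2(\ka'w_j\cdot a)$. By (a), the average over $t,x,\hat x$ is controlled by a seminorm of $\tilde\psi_0$ along the groups $H_j=\Z\,(M(u)w_j,\ r_jz)$.

Fix a power of two $N\geq d+2$. Repeated use of (b) bounds $|\cM(\psi)|$ in terms of the expectation of a box seminorm of some fixed order $s$. Each of its groups has the form $H^{(1)}_{j_1}+\dots+H^{(N)}_{j_N}$, where the superscripts denote independent samples of $(u,\ka,\ka',\ka'')$.

For a density one set of the $u$'s, all these groups have finite index. Their projections to $(\Z/Q)^d$ contain the $N$ samples of $z^*=r_1\cdots r_kz$. By Lemma \ref{arith}(ii), $z^*$ lies in a given hyperplane modulo $p$ with probability $O(1/p)$, and in a given hyperplane of $\Q_p^d$ with probability $0$. So the samples almost surely span each $\Q_p^d$, and they fail to span modulo $p$ with probability $O(p^{d-N})$. Hence they almost surely generate a closed subgroup of finite index $D$ in $\hat\Z^d$. The law of $D$ does not depend on $\psi$.

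By (E), applied to cubes, a box seminorm of $\tilde\psi_0$ along finite index subgroups depends only on their projections to $(\Z/Q)^d$. It equals $\|\psi_0\|_{U^s}$ when these projections are onto. So it is at most $D\|\psi_0\|_{U^s}$ when they have index at most $D$. This proves the lemma for $\psi_0$, and the other indices are symmetric.
\end{proof}

\section{Proof of Proposition \ref{CL}}\label{count}

We express $\cN_n$ through translates of closed orbits, as Eskin and Oh \cite{EO} did for Hecke points. We use the following consequence of the theorems of Ratner and Mozes--Shah.

\begin{thmC}[Gorodnik and Oh {\cite[Theorem 1.7]{GO}}]
Let $\bL$ be a connected $\Q$-group with $\bL(\A)/\bL(\Q)$ compact. Let $\bL_n\leq\bL$ be $\Q$-subgroups isomorphic to $\bS$, let $g_n\in\bL(\A)$, and let $\mu_n$ be the invariant probability measure on $g_n\bL_n(\A)\bL(\Q)/\bL(\Q)$. Let $\phi$ be continuous and $\eps>0$.

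Then, along a subsequence, there are a connected $\Q$-subgroup $\bM$ and elements $\de_n\in\bL(\Q)$, $h_n\in\bL_n(\A)$ such that
\[\de_n^{-1}\bL_n\de_n\subseteq\bM,\qquad g_nh_n\de_n\to g_*,\qquad|\mu_n(\phi)-\nu(\phi)|<\eps.\]
Here $\nu$ is the invariant probability measure on $g_*M_0\bL(\Q)/\bL(\Q)$ for a finite index subgroup $M_0\le\bM(\A)$. If $\bM$ has a simply connected semisimple Levi factor, then $M_0=\bM(\A)$.
\end{thmC}

In \cite{GO} the ambient group is semisimple and the test functions have a fixed level. To obtain the form above, embed $\bL$ in $\mathrm{SL}_N$, and extend and approximate $\phi$. Since $\bL(\A)/\bL(\Q)$ is compact, the $\de_n$ lie in one coset $\bL(\Q)\de$ along a subsequence, and we absorb $\de$ into $\bM$. Comparing supports then gives $\bM\subseteq\bL$.

\subsection{Reduction to closed orbits}
Let $\bV$ be the vector group of dimension $d$. For $h\in\bH$, $x\in\bV$ and a similitude $M$, consider the map $(a,v)\mapsto h(a(x+Mv))$ from $\mathrm{SO}_d\times\bV$ to $\bG$. These maps generate a unipotent $\Q$-group $\bP$. Write $y_{x,M}\in\bP(\R)$ for the map with $h=g$. Rational similitudes are dense, so \eqref{gen} gives
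\begin{equation}\label{gen2}
\text{each character $\chi\neq0$ of $\bP$ is irrational at some $y_{x,M}$ with $x,M$ rational.}
\end{equation}
The homomorphism $\operatorname{ev}(y)=(y(1,v_j))_j$ maps $\bP$ onto $\bC$.

Let $\bL=(\bP\rtimes\bV)\rtimes\bS^2$, where
\[(w\cdot y)(a,v)=y(a,v-w),\qquad((s,s')\cdot y)(a,v)=y(as,s'^{-1}v),\]
and $(s,s')$ acts on $\bV$ through $s'$. Let $\bL_n=\{(\iota_n(s),s)\}$. It commutes with $y_n=y_{0,B_n}$, which we regard as an adelic point with trivial finite part.

A point of $\bL(\A)/\bL(\Q)$ above $\cW^2$ is uniquely of the form $(\ka,\ka')w_0y$, with $\ka,\ka'\in\bS(\R)K$, $w_0\in[0,1)^d\times\hat\Z^d$ and $y\in\bP(\A)/\bP(\Q)$. Fix $\varphi\in C_c((0,1)^d)$ of integral $1$. For $\hat x\in(\Z/Q)^d$, define a continuous function by
\[\phi_{\hat x}=\varphi(w_{0,\infty})\prod_jF_j\bigl(\ka^{-1}(\hat x+\hat B\ka'(w_0+v_j)),\ y(1,v_j)\bigr)\]
at such points, and by $0$ elsewhere. The first argument of $F_j$ uses the finite components, and the second uses the natural map $\bG(\A)/\bG(\Q)\to\bG(\R)/\Ga$.

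Let $w=(w_\infty,w_f)\in\R^d\times B_n^{-1}\hat\Z^d$, and let $s$ be as in \eqref{M}. Write $\ka'^{-1}w=w_0-r$ with $r\in\Q^d$. Then
\[w\,y_n\,(\iota_n(s),s)\,\bL(\Q)=(\ka,\ka')\,w_0\,y_{x,M}\,\bL(\Q),\qquad x=Mr.\]
At the finite places $x=\ka^{-1}(B_n\ka'w_0-B_nw_f)$, so $x\in\Z^d$. If $\hat x=-B_nw_f\bmod Q$ and $n$ is large, the value of $\phi_{\hat x}$ at this point is $\varphi(w_{0,\infty})\prod_j\psi_j(x+Mv_j)$.

Now average over $w_f$, and over $w_\infty$ in a large ball. Then $x$ is asymptotically uniform in a large ball of $\Z^d$, and is independent of $w_0$. So we recover $\cN_n(\psi)$, multiplied by the probability of the event that defines $\sigma_n$. Almost all of this average comes from very large $|w_\infty|$.

Enumerate the characters of $\bP$ as $\chi_1,\chi_2,\dots$, and choose $R_n\geq n$ such that
\begin{equation}\label{Rn}
R_n\|\chi_i(y_n)\|\geq n\quad\text{whenever $i\leq n$ and $\chi_i(y_n)\notin\Z$}.
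\end{equation}

\begin{lem}\label{big}
Let $g_n=w_ny_n$ with $w_n\in\bV(\A)$ and $|w_{n,\infty}|\geq R_n$. Then any $\bM$ as in Theorem C maps onto $\bV\rtimes\bS^2$, and $\operatorname{ev}(\bM\cap\bP)=\bC$.
\end{lem}

Granting this, under $\nu$ the coordinates $\ka,\ka',w_0$ are uniform, and given them $\operatorname{ev}(y)$ is uniform in $\bC(\A)/\bC(\Q)$. So $\nu(\phi_{\hat x})$ does not depend on the sequence $w_n$, and $\mu_n(\phi_{\hat x})$ tends to this value uniformly in $|w_{n,\infty}|\ge R_n$. Its average over $\hat x$ is $|\cW|^2\cM(\psi)$. Taking $F_j=1$ shows that the conditioning event has probability tending to $|\cW|^2$. Proposition \ref{CL} follows.

\subsection{Proof of Lemma \ref{big}}\

\emph{Step 1: surjectivity.} Let $(\de'_n,\de''_n)$ be the image of $\de_n$ in $\bS^2$. The image of $\bM$ in $\bS^2$ contains the graph of conjugation by $C_n=\de_n'^{-1}B_n\de''_n$. If this image is proper, it equals that graph, so the $C_n$ are proportional to one another. Since $h_n\de_n$ has bounded image in $\bS(\A)^2$, the matrix $C_n$ differs from $B_n$ by bounded adelic factors. At the finite places this leaves finitely many possibilities for $C_n$, because the content is bounded. At the real place it gives $C_n\to\infty$. Hence the image is $\bS^2$.

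Levi factors are conjugate over $\Q$, so we may assume that $\bM=\bU\rtimes\bS^2$ with $\bU\leq\bP\rtimes\bV$. From now on we use only that $\de_n^{-1}\bL_n\de_n\subseteq\bM$ and that $g_n\de_n$ is bounded modulo $\bM(\A)$. We may therefore multiply $\de_n$ on the right by elements of $\bM(\Q)$, and assume that $\de_n\in\bP\rtimes\bV$.

If $\bU\subseteq\bP$, then the $\bV$-component of $\de_n$ is $\bS$-invariant, hence zero, and $w_n$ is bounded. This is false, so by irreducibility $\bU$ maps onto $\bV$. We may thus assume that $\de_n\in\bP(\Q)$.

\emph{Step 2: the annihilator.} Let $\Xi$ be the space of characters of $\bP$ that vanish on $\bM\cap\bP$. It is a module for $\bV\rtimes\bS^2$. The image of $\bU$ in $\Xi^*\rtimes\bV$ is the graph of an $\bS^2$-equivariant polynomial cocycle $\beta:\bV\to\Xi^*$ defined over $\Q$. The images of $y_n$ and $\de_n$ in $\Xi^*$ are $\bL_n$-invariant, and
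\begin{equation}\label{bdd}
w_n\cdot(y_n+\de_n)-\beta(w_n)\quad\text{is bounded in }\Xi^*(\A).
\end{equation}

Let $\Xi_1\subseteq\Xi$ consist of the $\bV$-invariant characters. These take the same value at $y_{x,M}$ and $y_{0,M}$. Let $\cH_l$ be the space of harmonic forms of degree $l$, and put $\rho_l(M)H=H\circ M$ for $H\in\cH_l$.

Consider an irreducible $\bS^2$-submodule $E\subseteq\Xi_1$. The second factor of $\bS^2$ acts on $E$ through copies of some $\cH_l$. By \eqref{gen2}, some $y_{0,M}$ has nonzero image in $E^*$, and this image is fixed by the graph of conjugation by $M$. By Schur's lemma $E^*\cong\operatorname{End}(\cH_l)$ over $\Q$, and
\begin{equation}\label{aE}
y_{0,M}\mapsto a_E(m)\rho_l(M),
\end{equation}
where $m$ is the multiplier of $M$.

The part of $\log g$ of type $\cH_l$ has the form $\sum_i|z|^{2i}H_i(z)$, so $a_E$ is a polynomial. By \eqref{gen2} it has an irrational coefficient. In particular $a_E(m_n)\notin\Q$ for all large $n$.

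No such $E^*$ is isomorphic to $\bV$, on which the first factor acts trivially. So $\beta$ vanishes on $\Xi_1$. By \eqref{bdd}, the numbers $\chi(\de_n)$ have bounded denominators for each $\chi\in\Xi_1$.

\emph{Step 3: $\Xi=\Xi_1$.} Suppose not. Then the space $\Xi_2$ of characters that are $\bV$-invariant modulo $\Xi_1$ is larger than $\Xi_1$. In $\Xi_2^*(\R)$ the expression in \eqref{bdd} equals $y_n+\de_n+D_n(w_{n,\infty})$, with $D_n$ linear and $\bL_n$-equivariant.

Fix an $\bS(\R)^2$-invariant inner product. The range of $D_n$ is orthogonal to the invariant vector $y_n+\de_n$, and $|D_n(w)|$ depends only on $|w|$. Hence $D_n(e_i)=O(1/R_n)$ for the standard basis vectors $e_i$.

For $\chi\in\Xi_2$ define $\chi'\in\Xi_1$ by $\chi'(y)=\chi(e_i\cdot y)-\chi(y)$. Then
\[\chi(D_n(e_i))=\chi'(y_n)+\chi'(\de_n)-\chi(\beta(e_i)),\]
and the last two terms are rational with bounded denominators. Let $\chi$ run over a basis and $i$ over $1,\dots,d$. The resulting $\chi'$ span a nonzero submodule of $\Xi_1$. By \eqref{aE}, one of the numbers $\chi'(y_n)$ is irrational for each large $n$. This contradicts \eqref{Rn}.

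\emph{Step 4: the sphere.} Suppose that $\operatorname{ev}(\bM\cap\bP)\neq\bC$. Then some character $\chi\neq0$ in $\Xi=\Xi_1$ factors through $\operatorname{ev}$. Thus
\[\chi(y_{x,M})=\sum_jP_j(x+Mv_j)\]
for polynomials $P_j$ with $P_j(0)=0$, and the sum does not depend on $x$. By scaling, the same is true of the homogeneous parts $P_{j,l}$ of each degree $l\geq1$.

The harmonic projection of $P_{j,l}$ is $H_{j,l}=\sum_{i\geq0}b_i|z|^{2i}\nabla^{2i}P_{j,l}$, where $b_0=1$ and the $b_i$ depend only on $d$ and $l$. The sums $\sum_j\nabla^{2i}P_{j,l}(Mv_j)$ vanish for $i\geq1$, being derivatives in $x$. Since $|Mv_j|$ \emph{does not depend on $j$}, we conclude that
\[\chi(y_{0,M})=\sum_{l\geq1}\sum_jH_{j,l}(Mv_j).\]

So the component of $\chi$ of type $\cH_l$ is homogeneous of degree exactly $l$ in $M$, and there is no component with $l=0$. Hence there is $E\subseteq\Xi_1$ with $l\geq1$ for which $a_E$ is an irrational constant $\alpha$.

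By Schur's lemma, $\de_n$ has image $t_n\rho_l(B_n)$ in $E^*$ for some $t_n\in\Q$. The harmonic forms of degree $l$ have no common zero in $\mathbb C^d\setminus\{0\}$. So the Nullstellensatz, applied to the columns of $B_n$, shows that $\rho_l(B_n)$ has bounded content. Now \eqref{bdd} says that the $t_n$ have bounded denominators and that $|\alpha+t_n|=O(m_n^{-l/2})$. This forces $\alpha\in\Q$, a contradiction. \qed

\section{Proof of Theorem \ref{mix}}\label{mixing}

\subsection{Reduction to a structure theorem}
By multilinearity we may assume that one of the functions, say $f_0$, satisfies $\E(f_0|\cD)=0$. We use induction on $k$.

Recall that $X$ is weakly mixing relative to $\cD$. For $k=1$, the function $h\mapsto\|\E(f_0T^hf_1|\cD)\|_2^2$ is non-negative, has mean zero, and is the Fourier transform of a complex measure. That measure has no atoms, and $c_{01}$ vanishes off a countable set. So dominated convergence applies.

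Let $k\geq2$, and suppose that the theorem holds for fewer functions but fails for $k+1$. Then some ultralimit $\mm$ of the averages $\E_{h\sim\sigma_n}$ satisfies
\begin{equation}\label{fail}
\mm\,\Bigl\|\E\Bigl(\prod_jT^{h_j}f_j\Bigm|\cD\Bigr)\Bigr\|_2^2>0,\qquad\E(f_0|\cD)=0.
\end{equation}
Two ingredients lead to a contradiction. The first says that the failure is algebraic.

\begin{prop}[Structure theorem]\label{str}
There is a $\Z^d$-system $Y$, with factors $X$ and $U$ that are relatively independent over the common factor $\cD$, with the following properties.

Each fibre over $u\in U$ carries a countable group $A_u$ of unimodular functions modulo constants, distinct elements being orthogonal. This field is measurable and $T$-equivariant. Moreover:
\begin{itemize}
\item[(i)] \eqref{fail} holds for some $f_j\in L^\infty(X)$ which lie, on each fibre, in the closed span of $A_u$.
\item[(ii)] There are a complete separable metric space $\Sigma$, commuting continuous isometric actions on $\Sigma$ of $\Z^d$ and of a $\sigma$-compact abelian group $\cG$, and measurable $T$-equivariant maps $b:A_u\to\Sigma$ under which compact sets have finite preimages.
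\item[(iii)] Call $u,u'$ equivalent if there is an isomorphism $\theta:A_u\to A_{u'}$ with $b\circ\theta=\tau\circ b$ for some $\tau\in\cG$. Then almost every $u$ lies in a class of positive measure.
\end{itemize}
\end{prop}

The second says that widely spread relations force periodicity.

\begin{lem}\label{alg}
Let a group $G$ act on an abelian group $N\neq0$ which is generated by the orbits of $P_0,\dots,P_k$. Let $H\lhd G$ have finite orbits on $N$, with $G/H$ finitely generated abelian. Let $L$ be a subspace of $(G/H)\otimes\R$ contained in no proper rational subspace.

Suppose that, for every homomorphism $\xi:G/H\to\R$ not vanishing on $L$, there are relations $\sum_jg_jP_j=0$ with $\min_{i\neq j}|\xi(g_i)-\xi(g_j)|$ arbitrarily large. Then some nonzero element of $N$ has a finite $G$-orbit.
\end{lem}

\begin{proof}[Proof of Theorem \ref{mix}]
We write the groups $A_u$ additively. The action of $\Z^d$ permutes the classes in (iii), with finite orbits. Choose a class $C$, with stabilizer $\Lambda\leq\Z^d$, and residues $r_j$ modulo $\Lambda$, such that the part of $\mm\|1_C\E(\prod T^{h_j}f_j|U)\|_2^2$ coming from $h_j\equiv r_j$ is positive. Replacing $f_j$ by $T^{r_j}f_j$, we may assume that $h_j\in\Lambda$. From now on we work over $C$.

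Let $A$ be one of the groups $A_u$, $u\in C$. Select measurably isomorphisms $\theta_u:A_u\to A$ with $b\theta_u=\tau_ub$. For $P\in A$, let $\phi_P$ represent $\theta_u^{-1}P$ on each fibre.

Let $G$ be the group of triples $(g,h,\tau)\in\operatorname{Aut}(A)\times\Lambda\times\cG$ with $bg=\tau T^hb$. We denote such a triple by $g$ and its other entries by $h(g),\tau(g)$. On the fibre over $u$, the function $T^h\phi_P$ is a multiple of $\phi_{g(h,u)P}$, where $g(h,u)\in G$ has entries $-h$ and $\tau_u\tau_{T^hu}^{-1}$. Hence:
\begin{itemize}
\item[(a)] For each $\eps>0$ there is a compact $\cC\subseteq\cG$ such that, for every $h$, we have $\tau(g(h,u))\in\cC$ outside a set of $u$ of measure $\eps$.
\item[(b)] For $P\in A$ and compact $\cC$, the set $\{gP:h(g)=0,\ \tau(g)\in\cC\}$ is finite, by (ii).
\end{itemize}

\emph{Step 1: bounded elements.} Let $B\leq A$ be $G$-invariant. Call $P$ \emph{bounded modulo $B$} if $\{gP:\tau(g)\in\cC\}$ is finite modulo $B$ for every compact $\cC$. Conjugation in $G$ preserves $\tau$, so these elements form a $G$-invariant subgroup $B'\supseteq B$. Iterating transfinitely from $0$, we reach a subgroup $A^\circ$ with $(A^\circ)'=A^\circ$.

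Let $Y_B$ be the factor generated by $U$ and the $\phi_P$ with $P\in B$. We claim that $\E(f|Y_B)=\E(f|\cD)$ for all $f\in L^\infty(X)$, at every stage $B$. This holds for $B=0$ and passes to unions.

Suppose it holds for $B$, and let $\E(f|\cD)=0$. Then $\E_{h\in\Lambda}\|\E(\bar fT^hf|Y_B)\|_2^2=0$. By the mean ergodic theorem in $Y\times_{Y_B}Y$, it follows that $\E_{h\in\Lambda}\|\E(\phi\,T^hf|Y_B)\|_2=0$ for all bounded $\phi$. If $P\in B'$, then (a) gives a finite set of elements $P'$, independent of $h$, such that
\[\|\E(f\phi_P|Y_B)\|_2=\|\E(T^hf\,T^h\phi_P|Y_B)\|_2\leq\sum_{P'}\|\E(\phi_{P'}T^hf|Y_B)\|_2+\sqrt\eps\,\|f\|_\infty.\]
Averaging over $h$ proves the claim for $B'$.

\emph{Step 2: relations.} By Step 1, the expansion of $f_0$ involves only elements $P\notin A^\circ$. Approximate the $f_j$, one at a time, by finite sums of terms $a(u)\phi_P$ with $a$ bounded. We obtain $P_0\notin A^\circ$, $P_1,\dots,P_k\in A$ and a compact $\cC$ with the following property. For $h$ in a set of positive $\mm$-measure there are $g_j\in G$ with
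\begin{equation}\label{rel}
\sum_jg_jP_j=0,\qquad h(g_j)=-h_j,\qquad\tau(g_j)\in\cC.
\end{equation}

Let $H$ consist of the $g$ for which $\tau(g)T^{h(g)}$ fixes every $b(P_j)$. Then $G/H$ is abelian. By (ii), $H$ has finite orbits on the module generated by the $P_j$.

By (a) we may assume that each $h\in\Lambda$ has a lift to $G$ with $\tau\in\cC$. Let $\gamma(h)$ be its image in $G/H$. By (b), the image of any lift of $h$ with $\tau$ in a given compact set differs from $\gamma(h)$ by an element of a finite set that does not depend on $h$. In particular $\gamma(h+h')-\gamma(h)-\gamma(h')$ takes finitely many values.

So $\gamma$ takes values in a finitely generated group $\Ga_1$, and $\gamma(h)=\ell(h)+O(1)$ for a linear map $\ell:\R^d\to\Ga_1\otimes\R$. Let $\Ga'$ be the common kernel of those $\xi\in\operatorname{Hom}(\Ga_1,\Z)$ with $\xi\circ\ell=0$, and let $G'\lhd G$ be its preimage. Then:
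\begin{itemize}
\item[(c)] The elements of $G$ with $\tau$ in a given compact set lie in finitely many cosets of $G'$.
\end{itemize}

By pigeonholing we may write $g_j=g_j'g_j^*$ in \eqref{rel}, with $g'_j\in G'$ and $g_j^*$ fixed. Pairwise equidistribution implies that $|\xi(h_i-h_j)|\to\infty$ in probability for every nonzero linear form $\xi$, because the characteristic functions tend to $0$ almost everywhere. So Lemma \ref{alg} applies to $G'$, to $L=\ell(\R^d)$, and to the images of the $g_j^*P_j$ in $A/A^\circ$.

It gives a nonzero element of $A/A^\circ$ with finite $G'$-orbit. By (c) this element is bounded modulo $A^\circ$, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{alg}}\

\emph{Step 1.} We show that $N$ is finitely generated over $\ker\xi$, for each nonzero $\xi:G/H\to\Z$. Let $N_0$ be the finitely generated group spanned by the $H$-orbits of the $P_j$. Put $N_{\leq t}=\sum_{\xi(g)\leq t}gN_0$. The subgroup $N_{-\infty}=\bigcap_tN_{\leq t}$ is $G$-invariant.

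Suppose that some $P_j$ lies outside $N_{-\infty}$. Choose $t$ so that all such $P_j$ lie outside $N_{\leq-t}$, and take a relation with gaps larger than $t$. Among these $j$, pick the one with the largest $\xi(g_j)$. Solving the relation for $P_j$ gives $P_j\in N_{\leq-t}$, a contradiction.

So $N=N_{-\infty}$. Hence $N_0\subseteq\sum_{-t\leq\xi(g)\leq-1}gN_0$ for some $t$, and likewise for $-\xi$. Therefore $N=\sum_{|\xi(g)|\leq t}gN_0$ for some $t$, as required.

\emph{Step 2.} We show that $N$ is a finitely generated group. By Hall's form of Hilbert's basis theorem \cite{H}, $N$ is Noetherian over $G$ and over each $\ker\xi$. So it suffices to find a nonzero submodule that is finitely generated as a group in any nonzero quotient $N'$ of $N$.

Choose a nonzero $H$-submodule $B_0\subseteq N'$ which is either finite and simple, or finitely generated and torsion-free with $B_0\otimes\Q$ simple. Put $B=\sum_ggB_0$. The group $G/H$ permutes the $H$-isotypic components of $B$ (or of $B\otimes\Q$) transitively. If there were infinitely many, some $\xi\neq0$ would vanish on their stabilizer, and $B$ would not be finitely generated over $\ker\xi$.

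So $H$ acts on $B$ through a finite quotient $H/H_0$, with $H_0\lhd G$. Then $G/H_0$ has a free abelian subgroup $\Ga$ of finite index. The $\Z[\Ga]$-module $B$ contains a copy of a domain $R=\Z[\Ga]/\mathfrak p$.

If some element of $\Ga$ were not integral over $\Z$ in $R$, a discrete valuation of the fraction field would be nonzero on $\Ga$. A multiple of it extends to some $\xi$. The valuation is unbounded below on $R$, so $R$ would not be finitely generated over $\Ga\cap\ker\xi$. Hence $R$ is finite over $\Z$, and its finitely many $G$-translates generate the required submodule.

\emph{Step 3.} If $N$ has torsion we are done. Otherwise a finite index subgroup of $G$ acts through a free abelian group $\Ga$ as above, by commuting integer matrices. If all joint eigenvalues $\chi$ have modulus one, they are roots of unity by Kronecker's theorem. A finite index subgroup then acts unipotently and fixes a nonzero vector.

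In the remaining case, the map $(\log|\chi|)_\chi$ has nonzero discrete image. So its kernel in $\Ga\otimes\R$ is a proper rational subspace, and some $\xi=\log|\chi|$ does not vanish on $L$.

Let $\ell\neq0$ be a linear form on $N\otimes\mathbb C$ with eigenvalue $\chi$. For $g\in G$, the number $|\ell(gP_j)|$ is either $0$ or comparable to $e^{\xi(g)}$. Take a relation with large gaps, and multiply it by an element of $G$ so that $\ell$ does not kill every term. After applying $\ell$, one term outweighs all the others, which is impossible. \qed

\section{Proof of Proposition \ref{str}}\label{arrays}

\subsection{Ordered arrays}
A \emph{direction} is an ordinal below $\omega^{k+1}$. Consider bounded functions $F(x,h^{t_1},\dots,h^{t_r})$, measurable in $x\in X$, where $t_1<\dots<t_r$ are directions and $h^t\in(\Z^d)^I$. Put
\[\E F=\mm_{t_1}\cdots\mm_{t_r}\int F\,d\mu,\]
so that later directions are averaged first. Let $S_{t,j}$ denote the translation of $x$ by $T^{h^t_j}$.

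Take a countable conjugation-invariant algebra of such functions which contains a dense subset of $L^2(X)$. We require it to be closed under $T^h$, $S_{t,j}^{\pm1}$, $\E(\cdot|\cD)$, integration in $x$, averaging over the last direction, and increasing relabellings of directions. Its spectrum is a standard probability space. On it the $T^h$ and $S_{t,j}$ are commuting measure preserving maps, and increasing relabellings preserve joint laws.

Let $\cA_J$ be the $\sigma$-algebra generated by the functions with directions in $J$. Let $\cB_J$ be generated by those among them that are $\cD$-measurable in $x$, and $\cZ_J$ by those that do not depend on $x$. We drop $J$ when it consists of all directions. Conditioning on $\cB$ or $\cZ$ amounts to applying $\E(\cdot|\cD)$ or $\int d\mu$ in the variable $x$. We record four facts.
\begin{itemize}
\item[(F1)] $\cA_J$ is independent of $\cB$ given $\cB_J$, and of $\cZ$ given $\cZ_J$. If $J_0\subseteq J<J'$, then $\cA_{J_0\cup J'}$ is independent of $\cZ_J$ given $\cZ_{J_0}$.
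\item[(F2)] If $J<s$, then any $k$ of the $S_{s,j}\cA_J$ are independent given $\cB$.
\item[(F3)] If $J<s$ and $F,G\in L^2(\cA_J)$, then
\[\E[S_{s,i}F\cdot S_{s,j}G]=\sum_\alpha c_{ij}(\alpha)\,\E\bigl[\E(F\chi_\alpha|\cZ)\,\E(G\bar\chi_\alpha|\cZ)\bigr],\]
where $\chi_\alpha$ is a unimodular eigenfunction of $X$ with eigenvalue $\alpha$.
\item[(F4)] If $J<J'$, then $\cA_J$ and $\cA_{J'}$ are independent given $\cX\vee\cZ$.
\end{itemize}

Here (F1) is immediate from the definitions, and (F2) is the induction hypothesis applied in direction $s$. Fact (F3) is the spectral theorem; the series converges uniformly because $c_{ij}(\alpha)\to0$.

For (F4), let $(e_i)$ be an orthonormal basis of $L^2(X)$ consisting of bounded functions. Then $\E(F|\cX\vee\cZ)=\sum_i\langle F,e_i\rangle e_i$, with inner products taken in $x$. Let $F,F'$ have directions in $J,J'$ respectively, and fix the variables in $J$. Then
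\[\mm_{J'}\Bigl|\langle F,F'\rangle-\sum_{i\leq N}\langle F,e_i\rangle\langle e_i,F'\rangle\Bigr|\leq\|F\|_\infty\Bigl(\sum_{i>N}\mm_{J'}|\langle F',e_i\rangle|^2\Bigr)^{1/2}.\]
The right side tends to $0$ uniformly in the fixed variables, which gives (F4).

\subsection{Saturation}
A \emph{mark} is a pair $(R,a)$ with $R\subseteq I$, $|R|\leq k-1$ and $a\in I\setminus R$. Let $V$ be a set of directions carrying marks $(R_t,a_t)$. For $p\in I^V$ with $p_t=a_t$ for all but finitely many $t$, put $\cX_p=\prod_tS_{t,p_t}S_{t,a_t}^{-1}\cX$. Define
\[\cY_V=\bigvee_p\cX_p,\qquad\cU_V=\bigvee\{\cX_p:p_t\in R_t\text{ for some }t\},\qquad\cP_V=\cB_V\vee\cU_V.\]
Write $\cF^t=\bigvee_jS_{t,j}\cF$, and $\cF^J$ for the iterate over a finite set $J$. If $t>V$ has mark $(R,a)$, then
\begin{equation}\label{roll}
S_{t,a}\cY_{V\cup t}=\cY_V^t,\qquad S_{t,a}\cU_{V\cup t}=\cU_V^t\vee\bigvee_{r\in R}S_{t,r}\cY_V.
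\end{equation}

\begin{lem}\label{sat}
Suppose that $V\mapsto\cF(V)\subseteq\cA_{V\cup J}$, defined for marked sets $V<J$, is increasing, is generated by its values on finite sets, and commutes with increasing relabellings that preserve marks. Let $V<V'<J$, where each mark of $V'$ occurs cofinally in $V$ and $V$ has no largest element. Then
\[\E(F|\cF(V\cup V'))=\E(F|\cF(V))\qquad(F\in L^2(\cA_{V\cup J})).\]
\end{lem}

\begin{proof}
We may assume that $F$ involves finitely many directions. Any finite subset of $V\cup V'$ can be relabelled into $V$ without moving these. So the left side has norm at most that of the right side, which is its projection.
\end{proof}

Our main use of Lemma \ref{sat} is with
\begin{equation}\label{FV}
\cF(V)=\cB_{V\cup J\cup s}\vee S_{s,j}\cU_V^J\vee\bigvee_{i\neq j}S_{s,i}\cY_V^J\qquad(V<J<s).
\end{equation}
By (F1) we may replace $\cB_{V\cup J\cup s}$ here by $\cB$.

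Let $W=[0,\omega^k)$. If the Cantor normal form of $t\in W$ ends in $\omega^ln$, give $t$ a mark with $|R|=l$, cycling through all such marks as $n$ varies. Give $0$ a mark with $R=\emptyset$. Then every mark is cofinal in $W$, and every mark with $|R|<|R_t|$ is cofinal below $t$.

\begin{lem}\label{adm}
Let $V$ be an initial segment of $W$, and let $V<J<s$ with $J$ finite. Given $\cB\vee\cU_V^{J\cup s}$, any $k$ of the $S_{s,i}\cY_V^J$ are independent, and each has the same law as it has given $\cB\vee S_{s,i}\cU_V^J$. Moreover, $\cX$ is independent of $\cB\vee\cU_W$ given $\cD$.
\end{lem}

\begin{proof}
Condition on $\cB$ throughout. By (F2), the first assertion follows from this claim: the law of $S_{s,j}\cU_V^J$ given $\bigvee_{i\neq j}S_{s,i}\cY_V^J$ depends only on $\bigvee_{i\neq j}S_{s,i}\cU^J_V$. We prove the claim by induction on $V$, for all $J,s,j$ at once. It is trivial for empty $V$, and it passes to limits by martingale convergence.

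Let $V=[0,t)$, and let $t$ have mark $(R,a)$. By \eqref{roll}, we must condition on $\bigvee_{i\neq j}S_{s,i}\cY_V^{t\cup J}$ and then reveal, in turn, $S_{s,j}\cU_V^{t\cup J}$ and the $S_{s,j}S_{t,r}\cY_V^J$ with $r\in R$. The first of these is covered by the induction hypothesis for $t\cup J$.

Suppose that the indices in $R'\subsetneq R$ have been revealed, and that $r$ is next. The mark $(R',r)$ is cofinal in $V$. Apply Lemma \ref{sat} to \eqref{FV}, with $V'=\{t\}$ carrying this mark, and translate by $S_{t,r}$. It shows that the conditional law of $S_{s,j}S_{t,r}\cY_V^J$ depends only on $S_{t,r}\cF(V)$. That $\sigma$-algebra consists of data already revealed and of the $S_{s,i}S_{t,r}\cY_V^J$ with $i\neq j$. The latter are among the permitted data for $V\cup t$, so the claim follows.

Finally, take $J=\emptyset$ and $s=t$ in the first assertion. Since $|R\cup\{a\}|\leq k$, it shows that $\cY_V$ is independent of $\cU_{V\cup t}$ given $\cU_V$. Induction gives the last assertion.
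\end{proof}

Let $y$ and $u$ be random elements generating $\cY_W$ and $\cP_W$, and let $\eta_u$ be the law of $y$ given $u$. For $s>W$, the \emph{line} $(S_{s,j}y)_j$ has a \emph{parameter} $p$ generating $\cB_{W\cup s}\vee\cU_W^s$. Let $\la_p$ be the law of the line given $p$. By Lemma \ref{adm}, any $k$ entries are independent under $\la_p$, with their respective laws $\eta$.

Now fix $W<t<s$ and consider the square $y_{aj}=S_{t,a}S_{s,j}y$. Its entries have parameters $u_{aj}$, its rows have parameters $p_a$, and its columns have parameters $q_j$. Given $\cB\vee\cU_W^{\{t,s\}}$, the following holds for every cell $(a_0,j_0)$.

\smallskip
\noindent(Q) \emph{The columns $j\neq j_0$ are independent, with laws $\la_{q_j}$. Given them, the entries $y_{aj_0}$ with $a\neq a_0$ are independent, and each is drawn from $\la_{p_a}$ conditioned on the rest of its row.}
\smallskip

The first sentence is Lemma \ref{adm}. For the second, reveal the entries one at a time. At each step apply Lemma \ref{sat} to \eqref{FV} with $J=\emptyset$, giving $t$ the mark $(R,a)$, where $R$ is the set of rows already revealed.

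Equivalently, (Q) says that the $k^2$ entries outside row $a_0$ and column $j_0$ are independent, and that these $k$ rows and $k$ columns are then completed independently, each by its own law. In this form it is symmetric in rows and columns.

Lemma \ref{sat} with $\cF(V)=\cP_V$ also shows that $p_a$ and $q_j$ are independent given $u_{aj}$. By relabelling, rows and columns have the same distribution.

\subsection{Unimodular functions}
Fix a line with parameter $p$, and a position $j$. Let $D_j^p$ be the positive contraction of $L^2(\eta)$ that conditions a function of $y_j$ on the other entries and then back on $y_j$. Let $H_j^p$ be the closure of its range.

For $i\neq j$, let $z$ denote the remaining $k-1$ entries, and put $R_{ij}(z)f=\E(f(y_j)|y_i,z)$. Then $R_{ij}(z)^*=R_{ji}(z)$.

\begin{lem}\label{det}
Almost surely, $D_j^p$ is the projection onto $H_j^p$.
\end{lem}

\begin{proof}
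Fix a cell $o=(a,j)$. Let $E_o,E_r,E_c,E_\Box$ denote conditioning on $o$, on the rest of its row, on the rest of its column, and on the remaining $k^2$ entries. Applying (Q) at a cell in the column of $o$, in its row, in neither, and at $o$ itself gives
\[E_\Box E_rE_o=E_\Box E_o=E_\Box E_cE_o,\qquad E_rE_oE_c=E_rE_c=E_rE_\Box E_c.\]
Hence $E_r(E_oE_cE_o)=(E_rE_\Box E_r)E_o$.

Let $\Phi(f_0,\dots,f_k)=\int\prod f_i\,d\la_{p_a}$, which is a bounded multilinear form on $L^2$. Let $D_i=D_a^{q_i}$ act on its $i$-th argument. Since $k$ columns are independent, the last identity reads
\[\Phi D_j=\Phi\prod_{i\neq j}D_i\qquad(j\in I).\]

For $i\neq j$ put $D'=\prod_{l\neq i,j}D_l$. Then $\Phi D_j=\Phi D_iD'=\Phi D_jD'^2$. Let $\bar D_l=\lim_nD_l^n$. Iterating, and using $k\geq2$, we get $\Phi D_j=\Phi D_j\bar D_l$ for all $l\neq j$. So $\Phi D_j=\Phi\prod_{l\neq j}\bar D_l$, and therefore $\Phi D_j^2=\Phi D_j$.

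Take $a=j$. We have shown that $(D_j^q)^2-D_j^q$ vanishes on $H_j^p$, for two parameters $p,q$ that are independent and identically distributed given $u$. By separability it vanishes on the essential span of the $H_j^p$, and this contains $H_j^q$ almost surely. It also vanishes on $(H_j^q)^\perp$.
\end{proof}

Thus $H_j^p$ consists of the functions of $y_j$ that are determined by the other entries. It is the $L^2$ space of a factor. The operator $R_{ij}(z)$ is a multiplicative unitary from $H_j^p$ onto $H_i^p$, and it vanishes on the orthogonal complement.

Take rows $a,b$ and columns $i,j$, and condition on all other rows and columns. By (Q), any three of the four remaining entries form a Markov chain. Computing $\E(f(y_{bj})|y_{ai})$ along both paths gives the \emph{rectangle identity}
\begin{equation}\label{rect}
R^a_{ij}C^j_{ab}=C^i_{ab}R^b_{ij},
\end{equation}
where $R^a$ and $C^j$ denote the operators of row $a$ and column $j$.

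\begin{lem}\label{lab}
For almost every $u$ there is a countable orthogonal family of unimodular functions in $L^2(\eta_u)$, taken modulo constants and called \emph{labels}, with the following properties.

Each $H_j^p$ is spanned by a group of labels, which we call \emph{valid} for $(p,j)$. The operator $R_{ij}(z)$ induces an isomorphism $\pi_{ij}$ between these groups, independent of $z$, which we call \emph{transport}. In a square, transport along rows preserves validity for columns and vice versa, and the two transports commute.
\end{lem}

\begin{proof}
Given the entries outside the rows $a,b$ and outside the columns $i,j$, complete the other columns twice independently. Mark the second completion by a prime. By \eqref{rect} and its version with $i,j$ exchanged,
\[R_{ij}^a(R_{ij}^{a\prime})^*\,C^i_{ab}=C^i_{ab}\,R^b_{ij}(R^{b\prime}_{ij})^*.\]
By (Q), the argument of $C^i_{ab}$ is independent of all the other arguments here. Exchanging the two completions gives the same identity for the adjoints. So $R^a_{ij}(z)R^a_{ij}(z')^*$ commutes with $C^i_{ab}(w)C^i_{ab}(w')^*$, for independent $z,z',w,w'$.

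Row and column parameters are independent and equally distributed given $u$. So the essential ranges of the operators $V=R_{ij}(z)R_{ij}(z')^*$, over all lines and positions at $u$, generate an abelian von Neumann algebra $\mathfrak A_u$.

Fix $p,i,j$. On $H_i^p$ the operators $V$ are commuting measure preserving automorphisms. They act ergodically, since their average is the projection onto the constants.

For bounded $\varphi$, the operator $K_\varphi=\E_z\varphi(z)R_{ij}(z)$ has the bounded kernel $\E(\varphi(z)|y_i,y_j)$. So the operators $K_\varphi K_\varphi^*$ are compact. They lie in the algebra generated by the $V$, and their ranges span $H_i^p$. Hence this ergodic action has discrete spectrum. Its eigenfunctions are therefore unimodular and simple, and they form a group modulo constants.

The projections onto these eigenfunctions are rank one elements of $\mathfrak A_u$. So eigenfunctions arising from different lines are proportional or orthogonal. The labels are those that occur with positive probability given $u$.

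Since $R_{ij}(z')^*R_{ij}(z)$ is diagonal on labels, $R_{ij}(z)$ takes labels to labels in a way that does not depend on $z$. Finally, two applications of \eqref{rect} give $R^a_{ji}R^a_{ij}C^j_{ab}=C^j_{ab}R^b_{ji}R^b_{ij}$. This identity and its transpose say that validity is preserved, and \eqref{rect} itself says that the transports commute.
\end{proof}

\subsection{Transport}
From now on we condition on a typical value of the $T$-invariant $\sigma$-algebra $\cZ_W$. Let $Y$ and $U$ be the systems generated by $(y,u)$ and by $u$. By Lemma \ref{adm}, $X$ and $U$ are relatively independent over $\cD$.

A line in direction $t$ has a \emph{datum} $\zeta$ generating $\cZ_{W\cup t}$. All columns of the square have the same datum $\zeta$, and by (F1) it is independent of each $p_a$. We claim:

\smallskip
\noindent(T) \emph{Given $p_a$ and $\zeta$, the parameters $q_i$ and $q_j$ are independent, and each has the law that it has given $(u_{ai},\zeta)$ or $(u_{aj},\zeta)$ respectively.}
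\smallskip

Indeed, apply Lemma \ref{sat} with $\cF(V)=S_{s,i}\cP_V\vee S_{s,j}\cP_V$. It shows that $p_a$ is independent of $(q_i,q_j)$ given $(u_{ai},u_{aj})$. Next, the $\chi_\alpha$ are functions of $u$. So by (F3), a function of $q_i$ with mean zero given $(u_{ai},\zeta)$ is orthogonal to every function of $q_j$. This proves (T).

Passing from position $i$ to position $j$ of a random line defines a Markov chain on $U$. By (F3) its $m$-step kernel is $\sum_\alpha c_{ij}(\alpha)^m\chi_\alpha\otimes\bar\chi_\alpha$. This is a \emph{bounded function}, by pairwise equidistribution.

Let $P$ be a label at $(a,i)$ that is valid for row $a$. It is valid for column $i$ if and only if its transport is valid for column $j$. By (T) these two equal events are conditionally independent, so they are conditionally trivial. Hence the validity of a label $(u,P)$ at position $a$ of a line depends only on whether the datum lies in a set $Z_a(u,P)$. The tuple $(Z_a)_a$ is preserved by transport and by $T$.

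A label can be transported $m$ times with positive probability. So its tuple occurs over a set of $u$ of positive measure. Each fibre is countable, so only countably many tuples occur. Transport from position $i$ to position $j$ then shows that $Z_i\subseteq Z_j$ up to null sets. Thus each label has a single \emph{type} $Z(u,P)$, a set of data of positive measure, and there are countably many types.

For a type $Z$, the labels with $Z(u,P)\supseteq Z$ form a group $A^Z_u$. Let $\mathsf P_Z$ be the projection onto their span. It is the conditional expectation onto a factor of $Y$ containing $U$.

\begin{proof}[Proof of Proposition \ref{str}(i)]
Let $\mathsf P_\zeta$ be the projection onto the labels whose type contains $\zeta$. We first show that it preserves $L^2(X)$.

For $f\in L^2(X)$, consider $G=\E(S_{s,j}f|\cF(W))$, with $\cF$ as in \eqref{FV} and $J=\emptyset$. By Lemma \ref{det}, $S_{s,j}^{-1}G=\mathsf P_\zeta f$, where $\zeta$ is the datum in direction $s$. So $S_{s,j}^{-1}G$ is measurable with respect to $\cA_W\vee\cZ$.

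Let $W'$ be a marked copy of $W$ with $W<W'<s$. By Lemma \ref{sat}, $G$ is unchanged if $W$ is replaced by $W\cup W'$. Replacing it by $W'$ then gives a projection of $G$ with the same norm, which is $G$ again. So $\mathsf P_\zeta f$ is also measurable with respect to $\cA_{W'}\vee\cZ$, and by (F4) with respect to $\cX\vee\cZ$.

Thus almost every $\mathsf P_\zeta$ preserves $L^2(X)$. So does $\mathsf P_Z$, which is the infimum of the $\mathsf P_\zeta$ along a typical sequence of data in $Z$.

By (F1), \eqref{fail} says that $\E(\prod_jS_{s,j}f_j|\cB)\neq0$, and this is unaffected by our conditioning. The integral $\int\prod f_j\,d\la_p$ sees only the component of $f_0$ in the span of the labels. Listing the types as $Z_1,Z_2,\dots$, this component is
\[\sum_i\mathsf P_{Z_i}\prod_{l<i}(1-\mathsf P_{Z_l})f_0.\]
Each summand is a bounded function on $X$ with zero expectation given $\cD$. So we may assume that $f_0=\mathsf P_Zf_0$ for a single type $Z$. Since $R_{j0}(z)$ preserves types, we may then replace each $f_j$ by $\mathsf P_Zf_j$. This proves (i) with $A_u=A_u^Z$.
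\end{proof}

\begin{proof}[Proof of Proposition \ref{str}(ii) and (iii)]
Let $\hat U=\{(u,P):P\in A_u\}$, with counting measure on the fibres. For $\zeta\in Z$ and $\xi\in\hat U$, put
\[\Theta_\zeta\varphi(\xi)=\E(\varphi(\pi_{10}\xi)\mid\xi,\zeta).\]
This is a measure preserving Markov operator commuting with $T$. Its adjoint is given by $\pi_{01}$. Let $\Pi=\E_{\zeta\in Z}\Theta_\zeta$.

Transport along three sides of a rectangle equals transport along the fourth. So (T) gives
\[\Theta_\zeta^*\Pi\Theta_\zeta=\Pi=\Theta_\zeta\Pi\Theta_\zeta^*\quad\text{on }L^2(\hat U).\]
Hence $\Pi=(\Theta_\zeta^*\Theta_\zeta)^n\Pi(\Theta_\zeta^*\Theta_\zeta)^n$ for all $n$. Letting $n\to\infty$ gives $\Theta_\zeta^*\Theta_\zeta\Pi=\Pi$, and likewise $\Theta_\zeta\Theta_\zeta^*\Pi=\Pi$.

So $\Theta_\zeta$ commutes with $\Pi$ and is isometric on its range. For $\varphi\in L^2(\hat U)$ it follows that $\Pi^m\varphi(\pi_{10}\xi)=\Pi^m\Theta_\zeta\varphi(\xi)$ almost surely.

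Since the $m$-step kernel on $U$ is bounded, we have $\Pi^m\varphi(\xi)=\int b(\xi)\varphi$ for a probability density $b(\xi)\in L^1(\hat U)$. Transport is bijective, so also $\sum_{P\in A_u}b(u,P)=O(1)$ pointwise. An infinite sequence of these densities in one fibre therefore tends to $0$ pointwise, and cannot converge in $L^1$. So compact sets have finite preimages in each $A_u$. The map $b$ is $T$-equivariant, and almost surely
\begin{equation}\label{b}
b(\pi_{10}\xi)=\Theta_\zeta^*b(\xi),\qquad b(\pi_{01}\xi)=\Theta_\zeta b(\xi).
\end{equation}

Let $\Sigma\subseteq L^1(\hat U)$ be the essential range of $b$. By \eqref{b}, the contractions $\Theta_\zeta^*$ and $\Theta_\zeta$ are mutually inverse on $\Sigma$, so they are isometries of it. Since the transports in a square commute, these isometries commute for almost all pairs of data.

The isometry group of $\Sigma$ is Polish. So the law of $\Theta_\zeta^*|_\Sigma$ is carried by a $\sigma$-compact subset of its support, and this subset generates an abelian group $\cG$ commuting with $T$. This proves (ii).

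By \eqref{b}, $m$ successive transports lead from $u$ to an equivalent point. The law of that point is absolutely continuous, which proves (iii).
\end{proof}

\section{Appendix: The hypotheses of Theorem \ref{main} are necessary}\label{app}

Let $\Delta=\{v_j\}\subseteq\Z^d$ be non-spherical. We follow \cite{Gr}. There are integers $c_j$ with $\sum c_j=0$, $\sum c_jv_j=0$ and $b=\sum c_j|v_j|^2\neq0$. For irrational $\alpha$, the set $S=\{x:\|\alpha|x|^2\|<\eps\}$ has positive density. If it contains a copy of $qn\Delta$, then $\|\alpha bq^2n^2\|\leq\eps\sum|c_j|$. For small $\eps$ and any $q$, this fails for infinitely many $n$.

Now let $d\leq4$, and let $\Delta$ consist of two points at distance $1$. Choose $\alpha$ with $\{2^j\alpha\}$ dense modulo $1$, and let $S=\{x:\|\alpha x_i\|<1/10\text{ for all }i\}$. Let $q'$ be the odd part of a given $q$.

If $z\in\Z^d$ and $|z|=2^{j+1}q'$, then $z=2^jz'$ with $z'\in\Z^d$ and $|z'|=2q'$. This is because a sum of four squares is divisible by $8$ only if all four are even. Some coordinate $z_i'$ is not divisible by $4$. Whenever $\|2^j\alpha-1/4\|<1/(100q')$, it follows that $\|\alpha z_i\|>1/5$, so $z\notin S-S$. Hence $S$ misses infinitely many distances in $q\N$, for every $q$.

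\end{document}
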